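\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\p{\partial}
\def\ve{\epsilon}
\def\R{\mathbb R}
\def\B{\mathcal B}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cD{\mathcal D}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\def\sL{\mathsf L}
\def\bU{\mathbf U}
\def\jx{\langle\xi\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Inviscid and hydrodynamic limits at the formation of a shock wave for 3-D compressible flows without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a solution of the 3-D full compressible Euler equations whose first singularity is a nondegenerate cusp, we justify the vanishing viscosity limit of the Navier--Stokes--Fourier system and the hydrodynamic limit of the hard sphere Boltzmann equation up to and including the blowup time. No symmetry is imposed, and vorticity and entropy are allowed. If $\ve$ denotes the viscosity or the Knudsen number, the uniform error at the blowup time has the exact order $\ve^{1/4}$. Near the blowup point, in a time window of length $\ve^{1/2}$ on both sides of it, the flow is described by a universal profile, the logarithmic derivative of the real Pearcey integral. For the Boltzmann equation we use well prepared data and assume that the temperature varies by a factor less than two. The proof extends the solution of the blowup system across the blowup time and splits the unknown into one bad and four good components. This gives estimates for the linearized viscous system which are uniform in $\ve$ at the scales of the cusp.
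\end{abstract}

\noindent{\bf Keywords:} shock formation, geometric blowup, vanishing viscosity, Boltzmann equation

\tableofcontents

\section{Introduction}

A compressive flow of an inviscid gas steepens until its gradient becomes infinite and a shock is born. In a real gas, viscosity and heat conduction intervene just before this happens. It is natural to ask whether the Euler equations still describe the gas at the moment of blowup, and what takes the place of the singularity.

Consider the Navier--Stokes--Fourier system for $u=(\rho,v,\theta)$, $x\in\R^3$,
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv(\rho v)=0,\\
\rho(\p_t+v\cdot\nabla)v+\nabla(\rho\theta)=\ve\dv\mathbb S,\\
\frac{1}{\gamma-1}\rho(\p_t+v\cdot\nabla)\theta+\rho\theta\dv v=\ve\,\mathbb S:\nabla v+\ve\dv(\mu_3\nabla\theta),
\end{cases}
\end{equation}
where $\gamma>1$, $\mathbb S=\mu_1(\nabla v+\nabla v^\top-\frac23\dv v\,I)+\mu_2\dv v\,I$, and $\mu_1>0$, $\mu_2\ge0$, $\mu_3>0$ are smooth functions of $\theta$. For $\ve=0$ this is the Euler system, with sound speed $c=\sqrt{\gamma\theta}$. Consider also the Boltzmann equation for $F(x,\xi,t)$,
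\begin{equation}\label{BE}
\p_tF+\xi\cdot\nabla_xF=\ve^{-1}Q(F,F),
\end{equation}
where $Q$ is the symmetric bilinear collision operator for hard spheres. Formally $F$ tends to the Maxwellian $M[u]=\rho(2\pi\theta)^{-3/2}e^{-|\xi-v|^2/2\theta}$ of an Euler flow with $\gamma=5/3$.

Both limits are classical on closed time intervals on which the Euler flow is smooth. For \eqref{BE} this is due to T. Nishida \cite{Ni} and R. Caflisch \cite{Ca}; see also Guo--Jang--Jiang \cite{GJJ}. Shocks already present in the data were treated by Goodman--Xin \cite{GX} and Gu\`es--M\'etivier--Williams--Zumbrun \cite{GMWZ} for viscous systems, and by S.-H. Yu \cite{Yu} for the 1-D Boltzmann equation. For 1-D systems with artificial viscosity and small total variation, Bianchini--Bressan \cite{BB} proved $L^1$ convergence for all time.

The moment of shock formation has been analyzed in one space dimension. A.M. Il'in \cite{Il} found the Pearcey profile for scalar equations. Chaturvedi--Graham \cite{CG} obtained sharp rates for the Burgers equation up to the blowup time, and Wang--Yang--Zhang \cite{WYZ} followed that equation through shock development. The closest work to ours is that of Anderson--Chaturvedi--Graham \cite{ACG}. By matched expansions, which exploit a decoupling of the shocking and nonshocking characteristics, they obtained the sharp rate and the universal profile up to the blowup time for 1-D systems, including the Navier--Stokes equations. In several dimensions the inviscid singularity is by now well understood (see \cite{A2,CM,BSV,LS,AS,SV}). However, we know of no uniform convergence result that reaches it for multidimensional viscous flows, and of none for the Boltzmann equation, even for plane waves. The purpose of this paper is to prove both.

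We start from the method by which Ding--Yin \cite{DY} construct a shock for 1-D $n\times n$ conservation laws. They extend the smooth solution of Alinhac's blowup system \cite{A1} across the blowup time, and choose unknowns of which only one carries the leading singularity. We use the same two devices to insert a viscous layer in place of a shock. The main new difficulty is the linearized problem. Energy estimates lose an uncontrolled power of $|t|$, the time to blowup, while integration along characteristics loses tangential derivatives. We show that, in norms adapted to the cusp, the power lost by the energy method \emph{does not depend on the number of derivatives}. It can then be won back along characteristics in finitely many steps.

Write $x=(x_1,y)$ with $y\in\R^2$, and $\lambda(u;n)=v\cdot n+c|n|$. Let $u^0$ be an Euler flow on $[t_0,0]$ which blows up at $(x,t)=0$. We impose Alinhac's nondegenerate cusp condition \cite{A2}, with the $x_1$-axis normal to the front.
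\begin{itemize}
\item[(H1)] $u^0$ takes values in a compact subset of $\{\rho>0,\theta>0\}$. There is a constant state $u_\infty$ such that $(1-\chi)(u^0-u_\infty)\in C^\infty([t_0,0];H^\infty(\R^3))$ for each $\chi\in C_0^\infty(\R^4)$ equal to $1$ near $0$.
\item[(H2)] There are functions $\varphi(\zeta,y,t)$ and $V(\zeta,y,t)$, smooth near $0$ in $\{t\le0\}$, such that $\varphi(0)=0$, $\nabla_y\varphi(0)=0$ and
\[
u^0(\varphi,y,t)=V,\qquad \p_t\varphi=\lambda\big(V;(1,-\nabla_y\varphi)\big).
\]
\item[(H3)] At the origin, $\varphi_\zeta=0$, $\nabla_{\zeta,y}\varphi_\zeta=0$, $\nabla^2_{\zeta,y}\varphi_\zeta>0$ and $\varphi_{\zeta t}<0$.
\end{itemize}
Extend $(\varphi,V)$ smoothly to $t>0$ in any way, and rescale $\zeta$ so that $\varphi_{\zeta t}(0)=-1$. Give $(\zeta,y,t)$ the weights $(1,1,2)$, and denote by $O_k$ a smooth function vanishing to weighted order $k$. Then
\begin{equation}\label{cusp}
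\varphi_\zeta=3\kappa(\zeta-\ell(y))^2+q(y)-t+O_3,
\end{equation}
with $\kappa>0$, a linear form $\ell$ and a positive definite quadratic form $q$. Put
\[
\psi(y,t)=\varphi(\ell(y),y,t),\qquad u_\Sigma(y,t)=V(\ell(y),y,t),\qquad u_*=V(0).
\]
With all quantities evaluated at $u_*$, set
\begin{equation}\label{rbeta}
r=\frac{2}{\gamma+1}\Big(\frac\rho c,1,0,0,\frac{(\gamma-1)\theta}{c}\Big)^\top,\qquad
\beta=\frac1{2\rho}\Big(\frac43\mu_1+\mu_2+\frac{(\gamma-1)^2}{\gamma}\mu_3\Big).
\end{equation}
The profile is
\begin{equation}\label{Pearcey}
U(X,T)=-2\beta\,\p_X\log\int_\R e^{-G(a;X,T)/2\beta}\,da,\qquad G=\frac{\kappa a^4}{4}-\frac{Ta^2}{2}+Xa .
\end{equation}

\begin{theorem}\label{T1}
Assume (H1)--(H3). Fix $T_1\ge1$ and $0<\eta\le\frac12$, and put $\delta=\ve^{1/4}$. For small $\ve>0$, the smooth solution $u^\ve$ of \eqref{NS} with $u^\ve(t_0)=u^0(t_0)$ exists on $[t_0,T_1\delta^2]$ and has the following properties, with $C$ independent of $\ve$.
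\begin{itemize}
\item[(i)] For $t_0\le t\le0$,
\[
\|u^\ve(t)-u^0(t)\|_{L^\infty}\le C\ve(\ve^{1/2}+|t|)^{-3/2},
\qquad \|u^\ve(0)-u^0(0)\|_{L^\infty}\ge C^{-1}\ve^{1/4}.
\]
\item[(ii)] If $t=\delta^2T$, $y=\delta Y$ and $x_1=\psi(y,t)+\delta^3X$ with $|X|,|Y|,|T|\le T_1$, then
\[
\big|u^\ve(x,t)-u_\Sigma(y,t)-\delta\,U\big(X,T-q(Y)\big)\,r\big|\le C\delta^{2-\eta}.
\]
\end{itemize}
\end{theorem}

For \eqref{BE} we take $\gamma=5/3$, $\mu_2=0$, and the hard sphere coefficients $\mu_1,\mu_3$, which are positive multiples of $\sqrt\theta$. We assume, as in \cite{GJJ}, that for some constant $\theta_-$
\begin{equation}\label{temp}
\tfrac12\sup\theta^0<\theta_-<\inf\theta^0 .
\end{equation}
Let $M_-=M[(1,0,\theta_-)]$, and let $|\cdot|_-$ be the norm of $L^2_-=L^2(d\xi/M_-)$. Denote by $F_N[u]=M[u]+O(\ve)$ the Chapman--Enskog polynomial of order $N$, recalled in \S\ref{sCE}.

\begin{theorem}\label{T2}
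Assume (H1)--(H3) and \eqref{temp}, and let $T_1,\eta,u^\ve$ be as in Theorem \ref{T1}. For every large integer $N$ and all sufficiently small $\ve$, there are nonnegative data with
\begin{equation}\label{data}
\big\|F^\ve(t_0)-F_N[u^0(t_0)]\big\|_{H^2_xL^2_-}\le\ve^N .
\end{equation}
For all such data, \eqref{BE} has a nonnegative solution on $[t_0,T_1\delta^2]$, and
\begin{equation}\label{Best}
\sup_x\big|F^\ve(x,\cdot,t)-M[u^\ve(x,t)]\big|_-\le C\ve(\ve^{1/2}+|t|)^{-1-\eta/2}.
\end{equation}
In particular, (i) and (ii) hold for the density, velocity and temperature of $F^\ve$.
\end{theorem}

\begin{remark}
The nascent shock has thickness $\ve^{3/4}$, which is much larger than the mean free path. At leading order the collisions enter only through the number $\beta$.
\end{remark}

\begin{remark}
Regularity in characteristic coordinates is proved to finite order, for open sets of data, in \cite{A2,CM,LS,AS,SV}. We assume it to infinite order and do not count derivatives. The Appendix shows that flows satisfying (H1)--(H3) and \eqref{temp} exist for all $u_*$, $\kappa$ and $q$. Our proofs also cover plane waves: one deletes the variable $y$.
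\end{remark}

\begin{remark}
The theorems pass the blowup time by an arbitrary multiple of $\ve^{1/2}$. They make no claim about a time interval of fixed length after it.
\end{remark}

In \S2 we extend the Euler flow across the blowup time and introduce the good and bad components. In \S3 the viscous layer is inserted. The uniform linear estimate is proved in \S4. In \S5 we construct approximate solutions of arbitrary accuracy and prove Theorem \ref{T1}. In \S6 they are applied to the Boltzmann equation.

\section{Geometric blowup of the Euler system}

\subsection{Simplification of the system}

Let $\pi$ be the projection of $\R^5$ onto the components $(v,\theta)$. System \eqref{NS} has the form
\begin{equation}\label{P}
P(u):=\p_tu+\sum_jA_j(u)\p_ju-\ve\sum_{j,k}B_{jk}(u)\p_j\p_ku-\ve\Gamma(u)(\nabla\pi u,\nabla\pi u)=0,
\end{equation}
where $B_{jk}=\pi B_{jk}\pi$ and $\Gamma$ is bilinear. With $A_0=\mathrm{diag}\big(\frac\theta\rho,\rho I_3,\frac{\rho}{(\gamma-1)\theta}\big)$, the matrices $A_0A_j$ are symmetric. By Korn's inequality, if $u$ takes values in a compact set, then
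\begin{equation}\label{Korn}
\sum_{j,k}\int A_0B_{jk}(u)\p_kb\cdot\p_jb\,dx\ge c_0\|\nabla\pi b\|_{L^2}^2,\qquad c_0>0 .
\end{equation}

Extend $\psi$ from a neighbourhood of $0$ to a function in $C_0^\infty(\R^3)$, and put $z=x_1-\psi(y,t)$. Until the end of \S\ref{sapp} we use the global coordinates $(z,y,t)$. The coefficient of $\p_z$ in the Euler system is
\[
\cA(u,y,t)=\sum_jn_jA_j(u)-\p_t\psi,\qquad n=(1,-\nabla_y\psi).
\]

\begin{lemma}\label{Lw}
Near $(u_*,0,0)$ there is a smooth change of unknowns $u=\Phi(w;y,t)$, with $w=(w_1,w')\in\R\times\R^4$, such that:
\begin{itemize}
\item[(1)] $w_1=\lambda(u;n)-\p_t\psi$, $w'=0$ at $u=u_\Sigma(y,t)$, and $\Phi_w(0)e_1=r$;
\item[(2)] $\sA=\Phi_w^{-1}\cA\Phi_w$ satisfies $\sA e_1=w_1e_1$;
\item[(3)] the lower right $4\times4$ block $\sA'$ of $\sA$ is smoothly diagonalizable, with real eigenvalues bounded away from zero.
\end{itemize}
\end{lemma}

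\begin{proof}
Take for $w'$ the entropy, two components of $v$ orthogonal to $n$, and $v\cdot n/|n|-2c/(\gamma-1)$, minus their values at $u_\Sigma(y,t)$. These are independent Riemann invariants of the simple eigenvalue $w_1$ of $\cA$. At the origin its eigenvector is $r$, and $r\cdot\nabla_uw_1=1$. This gives (1) and (2). The other eigenvalues are $w_1-c|n|$, which is semisimple of multiplicity three, and $w_1-2c|n|$.
\end{proof}

In these unknowns the Euler system reads
\begin{equation}\label{Ew}
\p_tw+\sA(w,y,t)\p_zw=H(w,\nabla_yw,y,t),
\end{equation}
where $H$ is smooth, and affine in $\nabla_yw$. Put $\sB=\Phi_w^{-1}(\sum n_jn_kB_{jk})\Phi_w$, and let $l$ be the left eigenvector with $l\sA=w_1l$ and $le_1=1$. At the origin, \eqref{rbeta} gives
\begin{equation}\label{beta}
l\,\sB e_1=\frac{r\cdot A_0B_{11}r}{r\cdot A_0r}=\beta>0 .
\end{equation}

\subsection{Weights and function classes}

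For $t_0\le t\le T_1\delta^2$ define
\[
\sigma=\big((T_1+1)\delta^2-t\big)^{1/2},\quad d=(\sigma^6+|y|^6+z^2)^{1/6},\quad d_0=(|t|^3+|y|^6+z^2)^{1/6}.
\]
Thus $\delta\le\sigma\le d$ and $\sigma^2\sim\delta^2+|t|$. All constants below are independent of $\ve$. For $Z^\alpha=\p_z^{\alpha_z}\p_t^{\alpha_t}\p_y^{\alpha_y}$, let $|\alpha|$ be the order and $[\alpha]=3\alpha_z+2\alpha_t+|\alpha_y|$ the weight.

A family $g=g_\ve$, defined in a fixed neighbourhood of the origin or in a specified part of it, belongs to $S^p$ if $|Z^\alpha g|\le C_\alpha d^{p-[\alpha]}$ for all $\alpha$. With $d_0$ in place of $d$ we write $\dot S^p$. A family defined on $\R^3\times[t_0,T_1\delta^2]$ belongs to $\B^p$ if, for all $\alpha$,
\begin{itemize}
\item[(a)] $|Z^\alpha g|\le C_\alpha\sigma^{p-[\alpha]}$;
\item[(b)] $\sup_t\|(1-\chi)Z^\alpha g\|_{L^2}\le C_{\alpha,\chi}$ for each fixed $\chi\in C_0^\infty(\R^4)$ equal to $1$ near $0$.
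\end{itemize}
These classes decrease as $p$ increases, and exponents add under multiplication. For $p\le0$, a fixed cutoff maps $S^p$ into $\B^p$. We often use
\begin{equation}\label{rules}
\delta^kS^p\subset S^{p+k},\qquad \delta^k\B^p\subset\B^{p+k}\quad(k\ge0),\qquad \ve=\delta^4 .
\end{equation}

\subsection{Extension across the blowup time}

The map $(a,T)\mapsto(Ta-\kappa a^3,T)$ is a diffeomorphism from $\{\kappa a^2>T\}$ onto $\mathcal G=\R^2\setminus(\{0\}\times[0,\infty))$. Write its inverse as $a=U_0(X,T)$. Then
\begin{equation}\label{U0}
\p_TU_0+U_0\p_XU_0=0,\qquad \p_XU_0=-(3\kappa U_0^2-T)^{-1}.
\end{equation}
On the weighted cone
\[
\mathcal C=\{(z,y,t)\ne0:\ t\le|z|^{2/3}+q(y)/2\},
\]
which contains $\{t\le0\}\setminus\{0\}$, one has $(z,t-q(y))\in\mathcal G$. Set $\bU_0=U_0(z,t-q(y))$. By homogeneity, $\bU_0\in\dot S^1$ on $\mathcal C$.

\begin{lemma}\label{Lext}
Near the origin, $u^0=\Phi(w^0)$ extends to $\mathcal C$ so that
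\begin{equation}\label{w0}
w^0_1-\bU_0\in\dot S^2,\qquad (w^0)'\in\dot S^3,\qquad u^0-u_\Sigma-\bU_0r\in\dot S^2 .
\end{equation}
Where $t\le T_1\delta^2$ and $d_0\gtrsim\delta$, the extension solves the Euler system up to an error which is $O(\delta^k)$, with all its derivatives, for every $k$.
\end{lemma}

\begin{proof}
Put $\tilde\zeta=\zeta-\ell(y)$. By \eqref{cusp}, the equation $x_1=\varphi$ becomes
\[
z=\kappa\tilde\zeta^3-(t-q(y))\tilde\zeta+O_4 .
\]
Replace $(\tilde\zeta,y,t,z)$ by $(s\tilde\zeta,sy,s^2t,s^3z)$ and divide by $s^3$. The new equation is smooth up to $s=0$. There it has the simple root $\tilde\zeta=-\bU_0$ on the compact set $\mathcal C\cap\{d_0=1\}$. The implicit function theorem gives a root $\tilde\zeta\in-\bU_0+\dot S^2$, at which $\varphi_\zeta\sim d_0^2$. We define $u^0=V$ at this root, which agrees with (H2) for $t\le0$. Under this substitution every $O_k$ becomes an element of $\dot S^k$.

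Let $\mathcal T=\p_t+\sum_{j=2,3}A_j(V)\p_j$ in the variables $(\zeta,y,t)$, and let $\tilde n=(1,-\nabla_y\varphi)$. The Euler operator applied to $u^0$ equals $\varphi_\zeta^{-1}$ times
\begin{equation}\label{bsys}
\varphi_\zeta\mathcal TV+\Big(\sum_j\tilde n_jA_j(V)-\p_t\varphi\Big)V_\zeta .
\end{equation}
This smooth function vanishes for $t\le0$, so it is flat at $t=0$. The last assertion follows.

At the origin, \eqref{bsys} shows that $V_\zeta$ is parallel to $r$. Differentiating (H2) gives $V_\zeta\cdot\nabla_u\lambda=\varphi_{\zeta t}=-1$, so $V_\zeta(0)=-r$. Hence $V=u_\Sigma-\tilde\zeta r+O_2$. On $\tilde\zeta=0$ we have $\nabla_y\psi-\nabla_y\varphi=\varphi_\zeta\nabla\ell=O_2$, and so $w_1(u_\Sigma)=O_2$ by (H2). Therefore $w_1^0=-\tilde\zeta+O_2$ and $(w^0)'=O_2$.

For $t<0$, the last four equations of \eqref{Ew} read $\sA'\p_z(w^0)'=H'-\p_t(w^0)'$, and the right side is bounded. Thus $\p_\zeta(w^0)'=\varphi_\zeta\p_z(w^0)'$ vanishes to weighted order two. Since $(w^0)'=0$ on $\tilde\zeta=0$, we get $(w^0)'=O_3$.
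\end{proof}

Away from the origin we extend $u^0$ smoothly to $t>0$ by (H1), and join the two extensions with a fixed partition of unity. They agree to infinite order at $t=0$, so the error remains $O(\delta^k)$ in every Sobolev norm there.

\section{Analysis of the viscous layer near the blowup point}

\subsection{The behavior of the profile}

Choose $\chi_*(X,Y,T)$ with $1-\chi_*\in C_0^\infty(\R^4)$, vanishing near the compact set $\{|X|^{2/3}+q(Y)/2\le T\le T_1\}$. Put
\[
\chi_\delta=\chi_*\Big(\frac z{\delta^3},\frac y\delta,\frac t{\delta^2}\Big),\qquad
\bU=\delta\,U\Big(\frac z{\delta^3},\frac{t-q(y)}{\delta^2}\Big).
\]
Then $\chi_\delta\in S^0$. For $t\le T_1\delta^2$, its support lies in $\mathcal C$, and $d_0\sim d$ there. On the support of $1-\chi_\delta$ we have $d\sim\delta$.

\begin{lemma}\label{LU}
One has $\bU\in S^1$ and $\bU_t+\bU\bU_z=\beta\ve\bU_{zz}$. On the support of $\chi_\delta$, $\bU-\bU_0\in\ve S^{-3}$. Moreover,
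\begin{equation}\label{slope}
-\bU_z\le\sigma^{-2}+C\omega,\qquad\text{where }\ \omega:=\sigma^{-1}+\delta^2\sigma^{-4},\quad \int_{t_0}^{T_1\delta^2}\omega\,dt\le C .
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{Pearcey} is annihilated by $\p_T-\beta\p_X^2$, so the equation is the Cole--Hopf formula. For $(X,T)\in\mathcal G$, the function $G$ has a unique global minimum, at $a=U_0(X,T)$, and it is nondegenerate. Laplace's method with parameters gives, as $R\to\infty$,
\[
R^{-1}U(R^3X,R^2T)=\frac{\int ae^{-R^4G/2\beta}\,da}{\int e^{-R^4G/2\beta}\,da}=U_0(X,T)+O(R^{-4})\quad\text{in }C^\infty_{\rm loc}(\mathcal G).
\]
Taking $R=d_0/\delta$ proves the symbol estimates where $d/\delta$ is large. Where $d\sim\delta$ they follow by compactness.

If $t\le-\delta^2$, this and \eqref{U0} give $-\bU_z\le|t|^{-1}+C\ve|t|^{-3}\le\sigma^{-2}+C\delta^2\sigma^{-4}$. If $t\ge-\delta^2$, then $|\bU_z|\le C\sigma^{-2}\le C\delta^2\sigma^{-4}$.
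\end{proof}

\subsection{The first approximate solution}

By \eqref{beta} there is a constant vector $b_0$ with $\sA(0)b_0=\sB(0)e_1-\beta e_1$. Define
\begin{equation}\label{wa}
w^a=\chi_\delta w^0+(\bU-\chi_\delta\bU_0)e_1+\ve\bU_zb_0,\qquad
u^a=\chi_0\Phi(w^a)+(1-\chi_0)u^0,
\end{equation}
where $\chi_0$ is a fixed cutoff with small support, equal to $1$ near the origin.

\begin{lemma}\label{La}
We have $u^a(t_0)=u^0(t_0)$, $u^a-u_\infty\in\B^0$, and
\begin{gather}
w^a-\bU e_1\in S^2,\qquad u^a-u_\Sigma-\bU r\in S^2\quad\text{near the origin},\label{a1}\\
|Z^\alpha u^a|\le C_\alpha\sigma^{1-[\alpha]}\ \ (\alpha\ne0),\qquad |u^a-u^0|\le C\ve\sigma^{-3}\ \ (t\le0),\label{a2}\\
P(u^a)\in\ve\B^{-4}.\label{a3}
\end{gather}
\end{lemma}

\begin{proof}
All assertions but \eqref{a3} follow from Lemmas \ref{Lext} and \ref{LU}. Outside any fixed neighbourhood of the origin, $u^a-u^0=O(\ve)$ with all derivatives, and hence $P(u^a)=O(\ve)$. Near the origin, \eqref{a1} shows that modulo $\ve S^{-4}$
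\begin{equation}\label{res}
\Phi_w^{-1}P(u^a)\equiv\p_tw^a+\sA(w^a)\p_zw^a-H(w^a,\nabla_yw^a)-\ve\bU_{zz}\sB(0)e_1 .
\end{equation}
Indeed, $(\p_zw^a)^2$, $(\sB-\sB(0))\p_z^2w^a$, $\p_z^2(w^a-\bU e_1)$ and the remaining viscous terms lie in $S^{-4}$.

Where $d\sim\delta$, we have $\ve S^{-4}=S^0$. Here $H\in S^0$ and $\p_z(\chi_\delta(w^0)')\in S^0$. Since $\sA e_1=w_1e_1$,
\[
\p_tw^a\equiv\bU_te_1,\qquad \sA(w^a)\p_zw^a\equiv\bU\bU_ze_1+\ve\bU_{zz}\sA(0)b_0 .
\]
So \eqref{res} is congruent to $(\bU_t+\bU\bU_z-\beta\ve\bU_{zz})e_1=0$.

Where $\chi_\delta=1$, we have $w^a-w^0=We_1+\ve\bU_zb_0$ with $W=\bU-\bU_0\in\ve S^{-3}$. Subtract \eqref{Ew} for $w^0$. The difference of the terms $H$ lies in $\ve S^{-4}$, and
\begin{gather*}
\p_t(w^a-w^0)\equiv W_te_1,\qquad \big(\sA(w^a)-\sA(w^0)\big)\p_zw^0\equiv W\p_z\bU_0\,e_1,\\
\sA(w^a)\p_z(w^a-w^0)\equiv\bU W_ze_1+\ve\bU_{zz}\sA(0)b_0 .
\end{gather*}
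So \eqref{res} is congruent to $(W_t+\bU W_z+W\p_z\bU_0-\beta\ve\bU_{zz})e_1$, which vanishes by \eqref{U0} and Lemma \ref{LU}.
\end{proof}

\section{Uniform estimates for the linearized system}

The linearization of $P$ at $u^a$ is
\[
\cL=\p_t+\cA\p_z+\sum_{j=2,3}A_j\p_{y_j}-\ve\sum_{j,k}\tilde B_{jk}\p_j\p_k\pi+\ve E_1\cdot\nabla\pi+E_0,
\]
where $\p_j$ and $\nabla$ now refer to $(z,y)$. The matrices $\cA,A_j,\tilde B_{jk}$ are bounded, and by \eqref{a2} their derivatives $Z^\nu$, $\nu\ne0$, are $O(\sigma^{1-[\nu]})$. Also $E_0,E_1\in\B^{-2}$. Near the origin,
\begin{equation}\label{E0}
E_0a=(a\cdot\nabla_u\cA)\p_zu^a+S^{-1}a .
\end{equation}
For fixed $\ve$, this is a symmetric hyperbolic--parabolic system with smooth coefficients. Its Cauchy problem is well posed in $H^\infty$ (see \cite{Ka}).

\begin{theorem}\label{Tlin}
Let $p<-2$ and $g\in\B^{p-2}$. Then the solution of $\cL a=g$, $a(t_0)=0$, belongs to $\B^p$.
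\end{theorem}

\begin{proof}
Fix a small neighbourhood $\mathcal O$ of the origin in which $\chi_0=1$, Lemma \ref{Lw} applies, and $l\sB e_1\ge\beta/2$. There are four steps.

\medskip
\noindent\underline{\bf Step 1. An energy estimate whose loss is independent of the order}
\smallskip

Let $(b,b')_0=\int A_0(u^a)b\cdot b'$ and $\|b\|_0^2=(b,b)_0$. Integration by parts, \eqref{Korn} and $\ve\sigma^{-4}\le1$ give
\begin{equation}\label{L2}
\frac d{dt}\|b\|_0^2+c_1\ve\|\nabla\pi b\|_{L^2}^2\le C_0\sigma^{-2}\|b\|_0^2+2(b,\cL b)_0 .
\end{equation}
Fix $s$. With all sums taken over $|\alpha|\le s$, put
\begin{gather*}
N_\alpha=\sigma^{[\alpha]}\|Z^\alpha a\|_0,\qquad \cD_\alpha=\sigma^{[\alpha]}\|\nabla\pi Z^\alpha a\|_{L^2},\\
\mathcal N=\sum N_\alpha,\qquad \cD=\sum\cD_\alpha,\qquad \mathcal F=\sum\sigma^{[\alpha]}\|Z^\alpha g\|_{L^2}.
\end{gather*}
Write $\alpha'\prec\alpha$ if $|\alpha'|<|\alpha|$, or if $|\alpha'|=|\alpha|$ and $\alpha'_z>\alpha_z$. We claim that
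\begin{equation}\label{comm}
\begin{split}
&\cL Z^\alpha a=-\alpha_z(\p_z\cA)Z^\alpha a+f_\alpha,\\
&\sigma^{[\alpha]}\|f_\alpha\|_{L^2}\le C_s\Big(\sigma^{-2}\sum_{\alpha'\prec\alpha}N_{\alpha'}+\mathcal N+\ve\sigma^{-2}\cD+\mathcal F\Big).
\end{split}
\end{equation}
To see this, let $Z^\nu$ with $0\ne\nu\le\alpha$ fall on a coefficient.
\begin{itemize}
\item The term $(Z^\nu\cA)\p_zZ^{\alpha-\nu}a$ contributes $\sigma^{-2}N_{\alpha'}$, where $Z^{\alpha'}=\p_zZ^{\alpha-\nu}$. Here $\alpha'\prec\alpha$ unless $Z^\nu=\p_z$, which gives the displayed term.
\item The term $(Z^\nu E_0)Z^{\alpha-\nu}a$ contributes $\sigma^{-2}N_{\alpha-\nu}$.
\item The terms with $Z^\nu A_j$ contribute $\mathcal N$, because $\p_y$ has weight one.
\item The terms with $Z^\nu\tilde B_{jk}$ and $Z^\nu E_1$ contribute $\ve\sigma^{-2}\cD$.
\end{itemize}

A direct bound on the displayed term would make the loss proportional to $s$. To avoid this, split a vector $b$ in $\mathcal O$ into its component along the eigenvector $\Phi_we_1$ of $\cA$ and the $A_0$-orthogonal remainder. The remainder is $O(|\cA b|)$ by Lemma \ref{Lw}(3). The diagonal entry of $\p_z\cA$ along this eigenvector is $\p_zw^a_1=\bU_z+O(\sigma^{-1})$. Hence, by \eqref{slope},
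\begin{equation}\label{diag}
-A_0b\cdot(\p_z\cA)b\le(\sigma^{-2}+C\omega)A_0b\cdot b+C\sigma^{-2}|b|\,|\cA b| .
\end{equation}
This also holds outside $\mathcal O$, where $\p_z\cA$ is bounded.

If $\alpha_z\ge1$, write $Z^\alpha=\p_zZ^{\alpha''}$ and solve equation \eqref{comm} with index $\alpha''$ for $\cA\p_zZ^{\alpha''}a$. Since $\p_t$ and $\p_y$ have smaller weight than $\p_z$, we obtain
\begin{equation}\label{normal}
\sigma^{[\alpha]}\|\cA Z^\alpha a\|_{L^2}\le C_s(\sigma\mathcal N+\ve\cD+\sigma^3\mathcal F).
\end{equation}
Now $\frac d{dt}\sigma^{2[\alpha]}=-[\alpha]\sigma^{2[\alpha]-2}$. Combining \eqref{L2}--\eqref{normal} yields
\[
\begin{split}
\frac d{dt}N_\alpha^2+c_1\ve\cD_\alpha^2\le{}&(C_0+2\alpha_z-[\alpha])\sigma^{-2}N_\alpha^2+C_s\sigma^{-2}N_\alpha\sum_{\alpha'\prec\alpha}N_{\alpha'}\\
&+C_s\big(\omega\mathcal N^2+\ve\sigma^{-2}\mathcal N\cD+\mathcal N\mathcal F\big).
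\end{split}
\]
Note that $2\alpha_z-[\alpha]\le0$. Let $\mathcal E=\sum k_\alpha N_\alpha^2$, with constants $k_\alpha>0$ such that $k_\alpha/k_{\alpha'}$ is very small whenever $\alpha'\prec\alpha$. The cross terms then add up to at most $\sigma^{-2}\mathcal E$. The term $\ve\sigma^{-2}\mathcal N\cD$ is absorbed by the dissipation, at the cost of $C_s\ve\sigma^{-4}\mathcal N^2\le C_s\mathcal N^2$. Thus
\[
\mathcal E'\le\big((C_0+1)\sigma^{-2}+C_s\omega\big)\mathcal E+C_s\mathcal E^{1/2}\mathcal F .
\]
The equation shows that $\mathcal E(t_0)\le C_s$, and $\mathcal F\le C_s\sigma^{p-2}$. By Gronwall's inequality, $\mathcal E^{1/2}\le C_s\sigma^{p-C_0-1}$. Sobolev's embedding costs two more derivatives. So, with $p_0=p-C_0-7$,
\begin{equation}\label{rough}
\|Z^\alpha a\|_{L^2\cap L^\infty}\le C_\alpha\sigma^{p_0-[\alpha]}\qquad\text{for all }\alpha .
\end{equation}

\medskip
\noindent\underline{\bf Step 2. Estimates away from the blowup point}
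\smallskip

Let $\phi,\tilde\phi$ be smooth, equal to $0$ near the origin and to $1$ outside a compact set, with $\tilde\phi=1$ near the support of $\phi$. On this support all derivatives of the coefficients of $\cL$ are bounded. The usual energy estimate for $\phi a$ gives
\[
\|\phi a(t)\|_{H^s}\le C\int_{t_0}^t\big(\|\phi g\|_{H^s}+\|\tilde\phi a\|_{H^s}+\ve\|\tilde\phi a\|_{H^{s+1}}\big)\,dt' .
\]
Suppose that $\|\phi a\|_{H^s}\le C_{\phi,s}(1+\sigma^{k-3s})$ for all $\phi$ and $s$. Since $\ve\sigma^{-3}\le1$, the same then holds with $k+1$ in place of $k$. It holds for $k=p_0$ by \eqref{rough}, and hence for all $k$. Time derivatives are recovered from the equation. Thus $a$ satisfies condition (b), and $a\in\B^{p_0}$.

In particular, multiplying $a$ by a cutoff equal to $1$ near the origin changes $g$ by an element of $\B^{p-2}$. We may therefore assume that $a$ is supported in $\mathcal O$. It remains to prove
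\begin{equation}\label{gain}
a\in\B^k,\quad k+\tfrac12\le p\qquad\Longrightarrow\qquad a\in\B^{k+1/2},
\end{equation}
because finitely many applications of \eqref{gain} give $a\in\B^p$.

\medskip
\noindent\underline{\bf Step 3. Estimates of the good components}
\smallskip

Assume the left side of \eqref{gain}. Write $a=\Phi_w(w^a)\hat a$, and let $\equiv$ denote equality modulo $\B^{k-3/2}$. Then $g\equiv0$. The terms $A_j\p_{y_j}a$, $\ve E_1\cdot\nabla\pi a$ and $S^{-1}a$, and all second order terms except $\ve\Phi_w\sB\p_z^2\hat a$, lie in $\B^{k-1}$.

By \eqref{E0}, what is left of $\cL a$ is this last term and the linearization of
\[
\p_tu+\cA\p_zu=\Phi_w(\p_tw+\sA\p_zw)+\Phi_t .
\]
By \eqref{a1} and $\sA e_1=w_1e_1$, we have $\p_tw^a+\sA\p_zw^a\in S^{-1}$ and $(\hat a\cdot\nabla_w\sA)\p_zw^a=\bU_z\hat a_1e_1+S^{-1}\hat a$. Therefore
\begin{equation}\label{red}
\p_t\hat a+\sA\p_z\hat a+\bU_z\hat a_1e_1-\ve\sB\p_z^2\hat a\equiv0 .
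\end{equation}

Put $f=\hat a'-\ve(\sA')^{-1}(\sB\p_z\hat a)'$. Then $f-\hat a'\in\ve\B^{k-3}\subset\B^{k+1}$, and the last four rows of \eqref{red} become
\[
\p_tf+\sA'\p_zf\equiv0 .
\]
In particular $\p_zf\in\B^{k-2}$. Let $f_j$ be the components of $f$ in an eigenbasis of $\sA'$, with eigenvalues $\lambda_j$. Then $\p_zf_j\in\B^{k-2}$ and $(\p_t+\lambda_j\p_z)f_j\equiv S^{-2}f$. The commutator terms $(Z^\nu\lambda_j)\p_zZ^{\alpha-\nu}f_j$ are $O(\sigma^{k-1-[\alpha]})$. Using $d^{-2}\le|z|^{-2/3}$, we find
\[
\big|(\p_t+\lambda_j\p_z)Z^\alpha f_j\big|\le C_\alpha\big(\sigma^{-3/2}+|z|^{-2/3}\big)\sigma^{k-[\alpha]} .
\]
Integrate along a characteristic from its last entry into $\mathcal O$, where $f_j$ vanishes. Since $|\lambda_j|$ is bounded below, the integral of $|z|^{-2/3}$ over a time interval of length $O(\sigma^2)$ is $O(\sigma^{2/3})$. Summing over dyadic values of $\sigma$, and using $k<-2$, we get $|Z^\alpha f_j|\le C_\alpha\sigma^{k+1/2-[\alpha]}$. Hence $\hat a'\in\B^{k+1/2}$.

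\medskip
\noindent\underline{\bf Step 4. Estimate of the bad component}
\smallskip

Let $b=l\hat a$. By Step 3, $\hat a-be_1\in\B^{k+1/2}$. Multiply \eqref{red} by $l$. Since $(\p_t+w_1^a\p_z)l\in S^{-1}$, we obtain the scalar equation
\[
\p_tb+w_1^a\p_zb+(\p_zw_1^a)b-\ve\tilde\beta\p_z^2b\equiv0,\qquad \tilde\beta=l\sB e_1>0,
\]
in which $y$ is a parameter. Put $k'=k+\frac12$. We prove $|Z^\alpha b|\le C_\alpha\sigma^{k'-[\alpha]}$ by induction along $\prec$.

The commutator of $Z^\alpha$ with the viscous term is $O(\ve\sigma^{k-5-[\alpha]})=O(\sigma^{k-1-[\alpha]})$. As in Step 1, the other commutators consist of $\alpha_z(\p_zw_1^a)Z^\alpha b$ and of terms covered by the induction hypothesis. Thus
\[
\big|\big(\p_t+w_1^a\p_z+(\alpha_z+1)\p_zw_1^a-\ve\tilde\beta\p_z^2\big)Z^\alpha b\big|\le C_\alpha\sigma^{k'-2-[\alpha]} .
\]
By \eqref{slope} and the maximum principle,
\[
\|Z^\alpha b(t)\|_{L^\infty}\le C_\alpha\int_{t_0}^t\Big(\frac{\sigma(t')}{\sigma(t)}\Big)^{2\alpha_z+2}\sigma(t')^{k'-2-[\alpha]}\,dt'\le C_\alpha\sigma(t)^{k'-[\alpha]} .
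\]
The last inequality holds because $2\alpha_z+2+k'-[\alpha]\le2+p<0$. This proves \eqref{gain} and the theorem.
\end{proof}

\section{Approximate solutions and proof of Theorem \ref{T1}}

\subsection{The iteration scheme}\label{sapp}

An \emph{expression of degree $k$} is a finite sum of terms, each a smooth function of $u$ times a product of $x$-derivatives of components of $u$ of total order $k$. In view of \S6, we consider more generally
\begin{equation}\label{PN}
\cP(u)=P(u)-\sum_{k=2}^N\ve^kX_k[u],
\end{equation}
where $X_k$ is any expression of degree $k+1$. The equation $\cP(u)=0$ need not be well posed.

\begin{lemma}\label{Lapp}
For every $N'$ and small $\ve$ there is a function $\bar u$ with
\begin{equation}\label{ubar}
\bar u(t_0)=u^0(t_0),\qquad \bar u-u^a\in\ve\B^{-2-\eta},\qquad \cP(\bar u)\in\delta^{N'}\B^0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $p=-2-\eta$. For $k\ge2$, \eqref{a2} gives $\ve^kX_k[u^a]\in\ve^k\B^{-2-3k}\subset\ve\B^{-4}$. Hence $\cP(u^a)\in\ve\B^{p-2}$ by \eqref{a3}. If $u-u^a\in\ve\B^p$ and $a\in\B^p$, then by \eqref{rules}
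\begin{equation}\label{contr}
(\cP'(u)-\cL)a\in\ve\B^{2p-3}+\ve^2\B^{2p-6}+\sum_{k=2}^N\ve^k\B^{p-3k-3}\subset\delta^{1/2}\B^{p-2}.
\end{equation}
Define $u^{(0)}=u^a$ and $u^{(m+1)}=u^{(m)}+a^{(m)}$, where
\[
\cL a^{(m)}=-\cP(u^{(m)}),\qquad a^{(m)}(t_0)=0 .
\]
If $\cP(u^{(m)})\in\delta^{m/2}\ve\B^{p-2}$, then $a^{(m)}\in\delta^{m/2}\ve\B^p$ by Theorem \ref{Tlin}. By \eqref{contr},
\[
\cP(u^{(m+1)})=\int_0^1\big(\cP'(u^{(m)}+sa^{(m)})-\cL\big)a^{(m)}\,ds\in\delta^{(m+1)/2}\ve\B^{p-2}.
\]
Take $\bar u=u^{(m)}$ with $m\ge2N'+1$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{sNS}

Return to Cartesian coordinates and put $(x',t')=(x,t)/\ve$. In these variables \eqref{NS} and \eqref{BE} hold with $\ve=1$. From now on, derivatives and Sobolev norms refer to $(x',t')$ unless otherwise stated. Elements of $\B^0$ are $O(\ve^{-3/2})$ in every $H^s$. Let $h=\ve\sigma^{-2}$. Then
\begin{equation}\label{h}
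C^{-1}\ve\le h\le\delta^2,\qquad \frac{dh}{dt'}=h^2,\qquad \int h\,dt'\le2\log\frac1\delta+C .
\end{equation}
By \eqref{a2} and $\bar u-u^a\in\delta^{1/2}\B^1$,
\begin{equation}\label{slow}
|\p_{x',t'}^\alpha\bar u|\le Ch,\qquad 1\le|\alpha|\le6 .
\end{equation}
Because of the factor $\delta^{1/2}$, the constant in \eqref{slow} is \emph{independent of $N$ and $N'$}, once $\ve$ is small in terms of them.

Take $\cP=P$ in Lemma \ref{Lapp}. The solution $u^\ve$ exists and stays smooth as long as $u^\ve-u_\infty$ is bounded in $H^4$ and $\rho,\theta$ are bounded below (see \cite{Ka}). Let $e=u^\ve-\bar u$, and suppose that $\|e\|_{H^4}\le\ve$. Then
\[
\p_{t'}e+\sum A_j(u^\ve)\p_je-\sum B_{jk}(u^\ve)\p_j\p_ke=f-\ve P(\bar u),\qquad e|_{t=t_0}=0 .
\]
By \eqref{slow} and the product inequalities, $\|f\|_{H^4}\le Ch(\|e\|_{H^4}+\|\nabla\pi e\|_{H^4})$. The commutators with $\p^\alpha$, $|\alpha|\le4$, obey the same bound in $L^2$. Let $\mathcal E=\sum_{|\alpha|\le4}\int A_0(u^\ve)\p^\alpha e\cdot\p^\alpha e$. Since $h$ is small, \eqref{Korn} absorbs the terms containing $\|\nabla\pi e\|_{H^4}$, and
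\[
\frac d{dt'}\mathcal E^{1/2}\le C_1h\,\mathcal E^{1/2}+C_{N'}\delta^{N'-2},
\]
with $C_1$ independent of $N'$. The time interval has length $O(\ve^{-1})$. So \eqref{h} gives $\mathcal E^{1/2}\le C_{N'}\delta^{N'-6-2C_1}$. For large $N'$ we obtain $\|e\|_{H^4}\le\ve^2$. By continuity, this holds up to $t=T_1\delta^2$. With \eqref{ubar}, it follows that
\begin{equation}\label{final}
\|u^\ve(t)-u^a(t)\|_{L^\infty}\le C\ve\sigma^{-2-\eta}\le C\delta^{2-\eta}.
\end{equation}

Now (ii) follows from \eqref{a1}, and the upper bound in (i) from \eqref{a2}. Since $U(\cdot,0)$ is smooth and $U_0(X,0)=-(X/\kappa)^{1/3}$ is not, they differ at some $X\ne0$. At $(z,y,t)=(\delta^3X,0,0)$, \eqref{w0}, \eqref{a1} and \eqref{final} give
\[
u^\ve-u^0=\delta\,(U-U_0)(X,0)\,r+O(\delta^{2-\eta}).
\]
This is the lower bound in (i). \qed

\section{Application to the Boltzmann equation and proof of Theorem \ref{T2}}

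\subsection{Estimates on the collision operator}

Write $M=M[u]$ and $\sL_uf=2Q(M,f)=-\nu_uf+K_uf$. Call $f$ \emph{microscopic} if $\int(1,\xi,|\xi|^2)f\,d\xi=0$. We use the following classical facts (see \cite{Ce,Gr,Guo}), which hold locally uniformly in $u$.
\begin{itemize}
\item $Q(f,g)$ is microscopic, and $\nu_u\sim\jx$.
\item $\sL_u$ is nonpositive in $L^2(d\xi/M)$, with kernel $M\,\mathrm{span}\{1,\xi,|\xi|^2\}$.
\item $M^{-1/2}K_uM^{1/2}$ has an integral kernel which is continuous off the diagonal and bounded by $Ck_{1/8\theta}$, where
\[
k_b(\xi,\xi_*)=(s+s^{-1})e^{-b(s^2+s_*^2)},\quad s=|\xi-\xi_*|,\quad s_*=\frac{|\xi-v|^2-|\xi_*-v|^2}{s}.
\]
For each $b>0$, $\int k_b\,d\xi_*\le C_b\jx^{-1}$.
\end{itemize}
We also use the bilinear estimate (see \cite{GPS,LYYZ})
\begin{equation}\label{bil}
|\jx^{-1/2}Q(f,g)|_-\le C\big(|\jx^{1/2}f|_-|g|_-+|f|_-|\jx^{1/2}g|_-\big).
\end{equation}
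Let $\mathcal W$ be the class of functions $g(u,\xi)$, smooth in $u$, such that $|\p_u^\alpha g|\le C_{\alpha,\tau}M[u]^{1-\tau}$ for all $\alpha$ and all $\tau\in(0,1)$, locally uniformly in $u$. It is stable under multiplication by $\xi$. By conservation of momentum and energy, $Q(\mathcal W,\mathcal W)\subset\mathcal W$.

\begin{lemma}\label{Lcoll}
(1) If $u$ lies in a compact set on which $\theta<2\theta_-$, then
\[
\int\frac{f\,\sL_uf}{M_-}\,d\xi\le-c_2|\jx^{1/2}f|_-^2+C\int\frac{f^2}{M}\,d\xi,\qquad c_2>0 .
\]
(2) For each microscopic $g\in\mathcal W$ there is a unique microscopic $f\in\mathcal W$ with $\sL_uf=g$.
\end{lemma}

\begin{proof}
Let $m$ be a Gaussian of temperature $\theta_m>\theta$. The kernel of $m^{-1}K_um$ is that of $M^{-1/2}K_uM^{1/2}$, multiplied by at most $\exp(a\,s|s_*|/\theta+Cs)$, where $a=|\frac{\theta}{2\theta_m}-\frac14|<\frac14$. Since $s|s_*|\le\frac12(s^2+s_*^2)$, it is bounded by $Ck_b$ for some $b>0$.

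(1) Take $m=M_-^{1/2}$. As $k_b$ is symmetric, Schur's inequality gives $|\int fK_uf/M_-|\le C|\jx^{-1/2}f|_-^2$. Large velocities are absorbed by $\nu_u$. On bounded sets $M_-\sim M$.

(2) Fix $u_1$ and a small $\tau>0$, and take $m=M[u_1]^{1-\tau}$. For $u$ near $u_1$, the kernel of $m^{-1}K_um$ is a continuous function of $\xi$ with values in $L^1(d\xi_*)$, and it tends to zero at infinity. So $K_u$ is compact on $mL^\infty$, and
\[
\sL_u:\jx^{-1}mL^\infty\to mL^\infty
\]
is Fredholm of index zero. Since $mL^\infty\subset L^2(d\xi/M)$, its kernel is the five-dimensional space above. Its range consists of microscopic functions. Hence it is an isomorphism between the microscopic subspaces, which do not depend on $u$.

The map $Q$ is bounded from $(\jx^{-1}mL^\infty)^2$ to $mL^\infty$. Thus $\sL_u$ and its inverse are smooth in $u$. Finally, $m\le CM[u]^{1-2\tau}$ for $u$ near $u_1$, and $\tau$ is arbitrary.
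\end{proof}

\subsection{The Chapman--Enskog polynomial}\label{sCE}

In this subsection we use the original variables $(x,t)$. We define expressions $G_k[u]$ of degree $k$ with coefficients in $\mathcal W$, and $\R^5$-valued expressions $X_k[u]$ of degree $k+1$. A prime denotes linearization in $u$.

Let $G_0=M[u]$. Given $G_0,\dots,G_k$, define $X_k$ by requiring that $M'[u]X_k+\xi\cdot\nabla_xG_k$ be microscopic. Then let $G_{k+1}$ be the microscopic solution of
\[
\sL_uG_{k+1}=\xi\cdot\nabla_xG_k+\sum_{i+j=k}G_i'[u]X_j-\sum_{\substack{i+j=k+1\\ i,j\ge1}}Q(G_i,G_j).
\]
The right side is microscopic, so Lemma \ref{Lcoll}(2) applies. It is classical \cite{Ce} that $\p_tu=X_0+\ve X_1$ is system \eqref{NS} with the hard sphere coefficients. Put $F_N[u]=\sum_{k=0}^N\ve^kG_k[u]$, and use these $X_k$ in \eqref{PN}. For every smooth $u$,
\begin{equation}\label{CE}
(\p_t+\xi\cdot\nabla_x)F_N-\ve^{-1}Q(F_N,F_N)=F_N'[u]\cP(u)+\sum_{k=N}^{2N}\ve^kH_k[u],
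\end{equation}
where $H_k$ has degree $k+1$ and coefficients in $\mathcal W$.

To obtain nonnegative data with \eqref{data}, let $u=u^0(t_0)$ and put
\[
F^\ve(t_0)=M+\mathbf 1_{\{|\xi|^2\le\Lambda\log(1/\ve)\}}(F_N-M).
\]
By \eqref{temp}, the discarded part is at most $\ve^N$ in $H^2_xL^2_-$ if $\Lambda$ is large. Then choose $\tau$ small in terms of $\Lambda$. On the retained set, $|F_N-M|\le C_\tau\ve M^{1-\tau}\le M$ for small $\ve$. So $F^\ve(t_0)\ge0$.

\subsection{Proof of Theorem \ref{T2}}

As in \cite{Ca}, we estimate the remainder of a truncated expansion. Following \cite{LYYZ}, we use two Maxwellian weights. Let $\bar u$ be given by Lemma \ref{Lapp} with $N'=N$. Put $\bar F=F_N[\bar u]$, $M=M[\bar u]$ and $F^\ve=\bar F+R$. For small $\ve$, the temperature of $\bar u$ stays in a compact subset of $(\theta_-,2\theta_-)$. In the variables $(x',t')$ of \S\ref{sNS},
\begin{equation}\label{R}
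(\p_{t'}+\xi\cdot\nabla)R-\sL_{\bar u}R=2Q(\bar F-M,R)+Q(R,R)-J,
\end{equation}
where $J$ is $\ve$ times the right side of \eqref{CE}.

A product of $x$-derivatives of $\bar u$ of total order $k\ge1$ lies in $\B^{1-3k}$. Hence $\|J\|_{H^2L^2_-}\le C_N\delta^{N-4}$. For the same reason, $\ve^kG_k[\bar u]$ and its derivatives are $O(\delta^{k-1}h)$. With \eqref{slow}, this gives, for $|\alpha|\le2$,
\begin{equation}\label{Fbar}
|\jx\p^\alpha(\bar F-M)|_-\le Ch,\qquad |\jx\p^\alpha M|_-\le Ch\quad(\alpha\ne0),
\end{equation}
where $C$ is independent of $N$ for small $\ve$. Define
\[
\mathcal E_1=\sum_{|\alpha|\le2}\iint\frac{|\p^\alpha R|^2}{M}\,d\xi\,dx',\qquad
\mathcal E_2=\|R\|_{H^2L^2_-}^2,\qquad \mathcal K=\|\jx^{1/2}R\|_{H^2L^2_-}^2 .
\]
By \eqref{data}, initially $\mathcal E_1+\mathcal E_2\le C\ve^{2N-3}$. The standard iteration, in which the loss term is implicit, gives a local nonnegative solution which continues as long as $\mathcal E_2$ is small (see \cite{LYY,LYYZ}). It needs only \eqref{bil}, \eqref{Fbar} and the boundedness of $K_{\bar u}$ on $L^2_-$.

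Suppose that $\mathcal E_2\le\ve^2$, and let $f_\alpha=(\p_{t'}+\xi\cdot\nabla-\sL_{\bar u})\p^\alpha R$. By \eqref{R}, \eqref{bil}, \eqref{Fbar}, and the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$,
\[
\|\jx^{-1/2}f_\alpha\|_{L^2L^2_-}\le Ch\mathcal K^{1/2}+C_N\delta^{N-4},\qquad |\alpha|\le2 .
\]
First multiply by $\p^\alpha R/M$. The operator $\sL_{\bar u}$ is nonpositive for this weight, and
\[
|(\p_{t'}+\xi\cdot\nabla)M^{-1}|\le Ch\jx^3M^{-1}\le ChM_-^{-1}.
\]
Next multiply by $\p^\alpha R/M_-$, and use Lemma \ref{Lcoll}(1) and the smallness of $h$. We obtain
\[
\frac{d\mathcal E_1}{dt'}\le C_2h\mathcal K+C_Nh^{-1}\delta^{2N-8},\qquad
\frac{d\mathcal E_2}{dt'}+c_2\mathcal K\le C\mathcal E_1+C_N\delta^{2N-8}.
\]
Let $\mathcal E=\mathcal E_1+(C_2/c_2)h\mathcal E_2$. Since $dh/dt'=h^2$,
\[
\frac{d\mathcal E}{dt'}\le C_3h\mathcal E+C_N\delta^{2N-12},
\]
with $C_3$ independent of $N$. By \eqref{h}, $\mathcal E_2\le C\ve^{-1}\mathcal E\le C_N\delta^{2N-20-2C_3}$. For large $N$ and small $\ve$, this is at most $\ve^4$. So the solution exists, and $\mathcal E_2\le\ve^4$, up to $t=T_1\delta^2$.

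By Sobolev's embedding and \eqref{Fbar}, $\sup_x|F^\ve-M[\bar u]|_-\le C\ve\sigma^{-2}$. By \eqref{ubar} and \eqref{final}, $|\bar u-u^\ve|\le C\ve\sigma^{-2-\eta}$. This proves \eqref{Best}. The moments are continuous on $L^2_-$, and $\ve\sigma^{-2-\eta}\le C\min(\delta^{2-\eta},\ve\sigma^{-3})$. Hence (i) and (ii) carry over to the fluid variables of $F^\ve$. \qed

\section{Appendix}

We check that flows satisfying (H1)--(H3) and \eqref{temp} exist for all $u_*$, $\kappa>0$ and positive definite $q$. The construction is Alinhac's \cite{A1}.

By Galilean invariance, assume that $u_*$ has zero velocity. Regard $r$ in \eqref{rbeta} as a vector field in $u$, and let $V^\sharp(\zeta)$ be the integral curve of $-r$ through $u_*$. Put
\[
\varphi^\sharp=c(u_*)t+\kappa\zeta^3+(q(y)-t)\zeta .
\]
With the notation of \eqref{bsys}, let $\Pi$ be the spectral projection of $\sum\tilde n_jA_j(V)$ for $\lambda=\lambda(V;\tilde n)$. Consider the blowup system
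\begin{equation}\label{CK}
\p_t\varphi=\lambda,\qquad
\Pi\mathcal TV+\Big(\sum_j\tilde n_jA_j-\lambda\Big)V_\zeta+\varphi_\zeta(1-\Pi)\mathcal TV=0 .
\end{equation}
Applying $\Pi$ and $1-\Pi$ shows that \eqref{bsys} vanishes on its solutions.

The pair $(\varphi^\sharp,V^\sharp)$ satisfies the two equations of \eqref{CK} with errors vanishing at the origin to ordinary order four and two, respectively. The plane $t+\zeta=0$ is noncharacteristic there, since $\Pi+A_1-\lambda$ is invertible. The Cauchy--Kovalevskaya theorem gives an analytic solution with data $(\varphi^\sharp,V^\sharp)$ on this plane. It differs from $(\varphi^\sharp,V^\sharp)$ by terms of order three. Since the derivatives of $\lambda$ with respect to $\nabla_y\varphi$ vanish at the origin, the first equation then shows that $\varphi-\varphi^\sharp$ has order four. So (H2) and (H3) hold, with the given $\kappa$ and $q$. Arbitrary analytic terms of order four may be added to the data, so the flow need have neither symmetry nor constant entropy.

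This defines an Euler flow for $|x|<4R_0$ and small $t\le0$, which is smooth except at the origin. Choose smooth data at $t=0$, close to $u_*$, which agree with this flow for $R_0\le|x|\le3R_0$ and equal $u_*$ for $|x|\ge4R_0$. Solve the Euler system backward for a short time. By finite speed of propagation, the two flows agree near $|x|=2R_0$. Taking the first inside this sphere and the second outside gives (H1). If $R_0$ and $|t_0|$ are small, \eqref{temp} holds as well.

\end{document}
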